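# Twisted Floer homology grows exponentially with the JSJ decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a torus in a closed irreducible 3-manifold $Y$, and let $\omega(F)\neq0$. Ai and Ni proved that $\underline{HF}^+(Y;\Lambda_\omega)$ has dimension one only if the complement of $F$ is a product. We prove that the dimension is at least $2^n$, where $n$ counts the non-product JSJ pieces of the complement with at least two boundary tori. This is sharp for every $n$. The main tool is that the normalized rank of sutured Floer homology is supermultiplicative along every incompressible torus, including null-homologous ones. It also gives exponential lower bounds for $\widehat{HF}$, and the sharp satellite inequality $\dim\widehat{HFK}(P(K))\ge2\dim\widehat{HFK}(K)-1$.

## 1. Introduction

Manifolds are compact and oriented, and $M|T$ denotes $M$ cut along $T$. We work in characteristic two, and $\Lambda$ is the universal Novikov field over $\mathbb F_2$.

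### Previous results

Let $Y$ be closed and irreducible, let $F\subset Y$ be a torus, and let $\omega\in H^2(Y;\mathbb R)$ satisfy $\omega(F)\ne0$. Put
$$d(Y,\omega)=\dim_\Lambda\underline{HF}^+(Y;\Lambda_\omega).$$
Ai and Peters [AP] showed that $d=1$ if $Y$ fibers with fiber $F$. Ai and Ni [AN] proved the converse; the monopole version is in [KM1]. The best related results I know are the following.

* One always has $d\geq1$ (Ni [Ni], Alishahi–Lipshitz [AL1]).
* Twisted Floer homology is multiplicative along tori *on which $\omega$ is non-zero* (Kronheimer–Mrowka [KM2], Wang [Wa], Bagherifard [Ba]). These theorems cannot be applied to a null-homologous torus.
* Baldwin and Sivek [BS] classified the genus one knots in $S^3$ whose zero-surgery has $d=2$.
* Hanselman, Rasmussen and Watson [HRW1] proved that a separating essential torus forces $\dim\widehat{HF}\ge5$. They consider the minimum $f(\tau)$ of $\dim\widehat{HF}$ over rational homology spheres with $\tau$ JSJ tori. I know of no earlier proof that $f(\tau)\to\infty$.
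* The conjectured inequality $\dim\widehat{HFK}(P(K))\ge\dim\widehat{HFK}(K)$ [Sh, Conjecture 1.2] was proved for $(1,1)$-patterns by Shen [Sh], and for non-zero winding number by Baldwin, Hanselman and Sivek [BHS].

### New results

Among the JSJ pieces of a manifold $M$:

* let $n(M)$ count those with at least two boundary tori, other than $T^2\times I$;
* let $\ell(M)$ count those with one boundary torus, other than the twisted $I$-bundle $\mathcal K$ over the Klein bottle.

Put $N(M)=n(M)+\ell(M)$.

**Theorem A.** *For $Y,F,\omega$ as above,*
$$d(Y,\omega)\ge2^{\,n(Y|F)}\qquad\text{and}\qquad d(Y,\omega)\ge2^{\,N(Y|F)/9}.$$
*The first bound is attained for every value of $n$. In the second, $9$ cannot be replaced by a number less than $2$.*

We have $n(Y|F)=0$ exactly when $Y|F\cong T^2\times I$, so the first case of Theorem A is the Ai–Ni theorem in characteristic two. Ai and Ni use real coefficients. We use bordered Floer theory and make no claim in characteristic zero.

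**Theorem B.** *Let $Y$ be closed and irreducible, with $\tau\ge1$ JSJ tori. For every $\omega$, including $\omega=0$,*
$$\dim\underline{\widehat{HF}}(Y;\Lambda_\omega)\ge\max\{2^{\,n(Y)+1},\,2^{\,N(Y)/9}\}.$$
*Moreover $2^{(\tau+1)/10}\le f(\tau)\le C^\tau$ for a constant $C$.*

**Theorem C.** *Let $K\subset S^3$ be a non-trivial knot. Let $P\subset S^1\times D^2$ be a pattern that is neither a core nor contained in a ball. Then*
$$\dim\widehat{HFK}(P(K))\ge2\dim\widehat{HFK}(K)-1 .$$
*Equality occurs for every odd value $\dim\widehat{HFK}(K)\geq3$.*

These results rest on one inequality. Suppose $\partial M$ consists of $k\ge1$ tori. Given a slope on each, let $(M,\mathbf v)$ be the sutured manifold with two sutures of the given slope on each torus. Let $h$ be the dimension of sutured Floer homology with generic twisted coefficients (§2.1). Define
$$\mu(M)=2^{-k}\min_{\mathbf v}h(M,\mathbf v).$$
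This is multiplicative under disjoint union. Call $M$ *good* if it is connected and irreducible and its boundary is a non-empty union of incompressible tori.

**Theorem D.** *If $T$ is an incompressible torus in a good manifold $M$, then $\mu(M)\ge\mu(M|T)$.*

The main case is when $T$ is null-homologous, so that no twisting on $M$ detects it. We twist on one side of $T$ only, to order $j$. The immersed curve of that side develops spirals as $j\to\infty$, and in the limit it breaks into arcs which we can count. Non-compact curves also appear in [BHS], where they are detected by their homology class.

## 2. Background

### 2.1 Twisted sutured Floer homology

Let $M$ be a balanced sutured manifold, $R$ a commutative $\mathbb F_2$-algebra, and $\theta\colon H_2(M)\to R^\times$ a character. In a Heegaard diagram the periodic domains form a direct summand of the group of domains. So $\theta$ extends to multiplicative *weights* on all domains. Counting disks with these weights defines the complex $SFC(M;\theta)$.

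The *generic* character is the tautological one, with values in the fraction field of $\mathbb F_2[H_2(M)]$. Let $h(M)$ be the dimension of the resulting homology.

Let $M^\circ$ be $M$ minus a ball, with one suture on the new sphere $S_0$. For closed $Y$ we have $SFH(Y^\circ)=\widehat{HF}(Y)$, and we put $h(Y)=h(Y^\circ)$. We use three standard facts.

**(S1)** Over a field, $\dim SFH(M;\theta)\ge h(M)$, since specialization cannot raise the rank of the differential.

**(S2)** If $\partial M\ne\emptyset$, then $SFC(M^\circ;\theta)$ is the mapping cone of multiplication by $1+\theta(S_0)$ on $SFC(M;\theta')$. Here $\theta'$ is the restriction of $\theta$ to a complement of $\mathbb Z[S_0]$. More generally, over a field, $SFH$ vanishes if $\theta\neq1$ on some embedded sphere. These are the connected sum formulas [J1, AL1]: the sphere contributes two bigons, and the ratio of their weights is its $\theta$-value.

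**(S3)** Let $S$ be a decomposing surface without closed components. Suppose that in each component of $R_\pm$ the closed curves of $\partial S$ are parallel, coherently oriented and homologically non-zero. If $M'$ is the decomposed manifold, then the $\mathrm{Spin}^c$ structures that are outer for $S$ contribute at least $h(M')$ to $h(M)$. Taut manifolds have $h>0$. This is Juhász's theorem [J2]; for twisted coefficients see [Ma, Theorem 3.4] and [AL2, §4.4].

### 2.2 Curves in the punctured torus

Give the once-punctured torus a complete hyperbolic metric of finite area. For a slope $v$, we also write $v$ for its simple closed geodesic. We write $a_v$ for the simple arc of slope $v$ from the puncture to itself, and $\Delta$ for the distance between slopes.

A *multicurve* is a finite sum $\gamma=\sum n_c(\gamma)\,c$ of primitive closed curves. The loop around the puncture is called *peripheral*. An *arc* is an immersed path from the puncture to itself, and it is *essential* if it cannot be homotoped into the puncture. The geometric intersection number $i$ is extended bilinearly, and $i(c,c)$ is twice the self-intersection number.

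**(C1)** Let $x,y$ be a basis of $\pi_1$ with slopes $\alpha,\beta$. For a cyclically reduced word $c$, the number of letters $y^{\pm1}$ is $i(c,a_\alpha)$, and the number of letters $x^{\pm1}$ is $i(c,a_\beta)$.

**(C2)** Suppose a loop $c$ can be drawn in the graph formed by a geodesic multicurve $\gamma$, using each edge at most $q$ times its multiplicity. Then $i(b,c)\le q\,i(b,\gamma)$ for every curve or arc $b$.

**(C3)** An essential arc $b$ can be turned into an embedded essential arc by smoothing crossings and discarding loops. Hence $i(b,\gamma)\ge\min_v i(a_v,\gamma)$.

To prove (C3), write $b=pqr$ with $q$ the loop at a self-crossing. The two smoothings give $pr$ and $pq^{-1}r$. If both were inessential, then in the universal cover $p$ and $r$ would lead to the same cusp, and $q$ would fix that cusp. Then $b$ would be inessential. Now induct on the number of crossings.

### 2.3 Bordered invariants

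A *bordered piece* is a connected manifold $Z$ with toral boundary and a distinguished boundary torus $T$. Every other boundary torus carries two parallel essential sutures. We regard $Z$ as a bordered sutured manifold [Za] whose bordered boundary is $T$ minus a disk. If $\partial Z=T$, this is an ordinary bordered manifold [LOT]. Write $(Z,v)$ for the result of putting two sutures of slope $v$ on $T$, and $Z(v)$ for the Dehn filling.

A weighted diagram gives a type D structure $\mathcal N(Z)$ over the torus algebra. Over a field $\Bbbk$, let $\langle\mathcal N,\mathcal N'\rangle$ be the dimension of the homology of the pairing of two such structures. Abbreviate $\langle\mathcal N(Z),\mathcal N(Z')\rangle$ to $\langle Z,Z'\rangle$.

**(B1)** The pairing of $\mathcal N(Z)$ and $\mathcal N(Z')$ computes $SFC((Z\cup Z')^\circ;\theta)$, where $\theta$ is given by the combined weights [Za], [AL2, Theorem 4.9]. Every $\theta$ arises in this way. The class $[S_0]$ is the difference of the copies of $T$ in $Z$ and in $Z'$.

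**(B2)** An extendable type D structure is represented by a multicurve with local systems. We record their ranks as multiplicities. If $\mathcal N,\mathcal N'$ have multicurves $\gamma,\gamma'$, drawn in one torus using the gluing, then
$$i(\gamma,\gamma')\le\langle\mathcal N,\mathcal N'\rangle\le i(\gamma,\gamma')+2\sum_c n_c(\gamma)n_c(\gamma').$$
A solid torus is represented by its meridian. See [HRW1, Theorem 1.5 and §4].

**(B3)** The multicurve $\gamma_Z$ of $Z$ satisfies $i(\gamma_Z,a_v)=\dim SFH(Z,v;\theta)$ [HRW1, §5], [HRW2].

**(B4)** Each component of $\gamma_Z$ is zero in $H_1(Z;\mathbb Q)$. This is a formal consequence of the $\mathrm{Spin}^c$ grading [HRW1, §6].

The paper [HRW1] is written over $\mathbb F_2$. Its classification and pairing results are algebraic, and they hold over any field once crossover arrows carry coefficients; see [KWZ, §5] and [HKK]. To use them for our pieces, we must check extendability.

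**Lemma 2.1.** *If the weights lie in a finite-dimensional commutative $\Bbbk$-algebra, then $\mathcal N(Z)$, regarded over $\Bbbk$, is extendable.*

*Proof.* Take a reduced model with idempotent summands $N_0,N_1$. Put $V_0=V_2=N_0$ and $V_1=V_3=N_1$. Give $V=\bigoplus V_i$ the differential $\partial$ whose component $V_i\to V_j$, for $i<j$, is the coefficient of $\rho_{i+1}\cdots\rho_j$.

An extension is a choice of coefficients $H\colon V_i\to V_j$ for the words $\rho_{i+1}\cdots\rho_3\rho_0\rho_1\cdots\rho_j$, subject to $\partial H+H\partial=\mathrm{id}$. So we must show that $V$ is acyclic.

Consider the genus one bordered diagram with the two standard $\alpha$-arcs and one boundary-parallel circle $\beta_0$. There are four rectangles between $\beta_0$ and the boundary, one of which contains the basepoint $z$. Put a second basepoint $z'$ in the remaining region. The type A module of this diagram has generators $q_0,\dots,q_3$, and its only operations are $q_i\cdot\rho_{i+1}\cdots\rho_j=q_j$. Its pairing with $\mathcal N(Z)$ is $V$.

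In the diagram for $Z$, the component of the complement of the $\beta$-circles that contains $z$ is planar and has no other basepoint. So in the glued diagram we can slide $\beta_0$ over the other $\beta$-circles until it is a small circle around $z$, inside the region of $z'$. It then misses all $\alpha$-circles, and we can wind for admissibility away from it. This diagram has no generators, so $V$ is acyclic. ∎

## 3. Lower bounds for single pieces

**Lemma 3.1.** *If a connected manifold $M$ has at least two boundary tori, then $h(M,\mathbf v)$ does not depend on $\mathbf v$.*

*Proof.* Distinguish a boundary torus $T$ and use the generic character, for which $\theta(T)\ne1$. By (B1) and (S2), the pairing with every solid torus vanishes. So $\gamma_M$ can be made disjoint from every slope, and is therefore a multiple of the peripheral curve. Apply (B3). ∎

**Lemma 3.2.** *Let $M$ be Seifert fibered over a surface $B$ with $k\geq2$ boundary circles, with exceptional fibers of orders $p_j$. Then $\mu(M)\ge2^{-\chi(B)}\prod p_j$.*

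*Proof.* By Lemma 3.1 we may take the sutures to be fibers. Decompose along vertical annuli joining $R_+$ to $R_-$, until the base consists of disks with at most one cone point each. Each cut adds two sutures and raises the Euler characteristic of the base by one.

A solid torus with $2m$ sutures, each winding $p$ times, has $h=2^{m-1}p$ [J3, §9]. Hence (S3) gives $h(M,\mathbf v)\ge2^{k-\chi(B)}\prod p_j$. ∎

Every good $M$ contains a connected, incompressible, Thurston norm-minimizing surface $S$ whose boundary is non-empty and coherently oriented on each torus. If $\partial M$ is connected, the slope of $\partial S$ is the rational longitude $\lambda$.

**Lemma 3.3.** *Let $M$ be good, with $k$ boundary tori. Then $\mu(M)\ge1$. If $S$ is not an annulus, then $\mu(M)\ge2$ when $k\ge2$, and $h(M,\lambda)\ge4$ when $k=1$.*

*Proof.* Let $\partial S$ meet the sutures minimally, in $e$ points. Place it in $R_+$ wherever it is parallel to them. The decompositions along $S$ and $-S$ are taut [Ga]. By (S3) each gives a non-zero summand. By [J2, Lemma 3.10], the Alexander gradings of these summands with respect to $S$ differ by $-\chi(S)+e/2$.

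Let $k=1$. If the suture slope is not $\lambda$, then $e>0$, so $h\ge2$. If it is $\lambda$, each decomposed manifold $M'$ is connected and has disconnected $R_-$. Then $H_1(M',R_-)$ is infinite, so $SFH(M')$ has Euler characteristic zero [FJR]. Thus $h(M')$ is even, and hence at least $2$. This gives $h(M,\lambda)\geq2$, and $h(M,\lambda)\ge4$ if $\chi(S)<0$.

Let $k\ge2$. By Lemma 3.1 we may choose sutures disjoint from $\partial S$. Use the generic character and a diagram with basepoints $z_i,w_i$ for the torus $T_i$. Let $\Phi_i$, respectively $\Psi_i$, count disks that cross $z_i$, respectively $w_i$, once and cross no other basepoint (compare [Ze]). These maps shift $\mathrm{Spin}^c$ structures by the class of a suture, so they preserve the $S$-grading.

The $\alpha$- and $\beta$-boundary degenerations through $z_i,w_i$ each count once [OS, Theorem 5.5], and their domains differ by $[T_i]$. The ends of the index two moduli spaces therefore give, on homology,
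$$\Phi_i^2=\Psi_i^2=0,\qquad\Phi_i\Psi_i+\Psi_i\Phi_i=(\text{unit})\cdot(1+\theta(T_i))\neq0.$$
They also show that operators with different indices commute. So each $S$-graded summand is a module over $M_2(\Bbbk)^{\otimes k}$, and its dimension is divisible by $2^k$. At least one such summand is non-zero, and at least two are if $\chi(S)<0$. ∎

A JSJ piece with boundary is Seifert fibered or hyperbolic, and a hyperbolic piece contains no essential annulus. Lemmas 3.2 and 3.3 therefore give the following.

**Corollary 3.4.** *A JSJ piece with at least two boundary tori, other than $T^2\times I$, has $\mu\ge2$.*

## 4. The figure-eight curve

Let $E_\alpha$ be the loop that runs along $a_\alpha$, circles the puncture, runs back, and circles the puncture in the opposite direction. In the notation of (C1), with $x'=yxy^{-1}$,
$$E_\alpha=xx'x^{-1}x'^{-1}.$$
This word has four letters $x^{\pm1}$ and four letters $y^{\pm1}$. The loop can be drawn close to $a_\alpha$ with three double points. Hence
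$$i(E_\alpha,a_\alpha)=4,\qquad i(E_\alpha,E_\alpha)\le6,\qquad i(c,E_\alpha)\le2\,i(c,a_\alpha)\tag{1}$$
for every closed curve $c$.

Let $W_\alpha$ be the bordered piece $T^2\times I$, with sutures of slope $\alpha$ on the other end.

**Lemma 4.1.** *With trivial weights, the multicurve of $W_\alpha$ is $E_\alpha$.*

*Proof.* Call the multicurve $\gamma$, and let $\Delta(\alpha,\beta)=1$. Filling along $\alpha$ or $\beta$ gives a solid torus with meridional or longitudinal sutures. So the corresponding pairings have dimensions $0$ and $2$.

The first shows that $\gamma$ misses $\alpha$, so its components are words in $x,x'$. By (B4), each has exponent sum zero. The manifold $(W_\alpha,\beta)$ is the Hopf link exterior with meridional sutures, so $i(\gamma,a_\beta)=4$. Thus the words have total length four in $x,x'$.

The only possibilities are twice the peripheral curve $xx'^{-1}$, the curve $x^2x'^{-2}$, and $E_\alpha$. The first pairs trivially with $\beta$. The second meets $a_\alpha$ twice, whereas $h(W_\alpha,\alpha)\ge4$ by Lemma 3.2. ∎

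In particular $i(E_\alpha,\beta)=2$.

**Lemma 4.2.** *Let $Z$ be a bordered piece with weights in a field and $\theta(T)=1$.*

1. *Every component $c\ne E_\alpha$ of $\gamma_Z$ satisfies $i(c,E_\alpha)=2\,i(c,a_\alpha)$. In particular, no component is peripheral.*
2. *If $\Delta(\alpha,\beta)=1$, then $i(\gamma_Z,a_\alpha)\le2\,i(\gamma_Z,\alpha)+2\,i(\gamma_Z,\beta)$.*

*Proof.* We have $Z\cup W_\alpha=(Z,\alpha)$. So (B1), (S2) and (B3) give $\langle Z,W_\alpha\rangle=2\,i(\gamma_Z,a_\alpha)$.

By (1), each component $c$ contributes at most $2\,i(c,a_\alpha)$ to the upper bound in (B2). This includes $c=E_\alpha$, which contributes at most $6+2$. So equality holds for every component, which proves the first statement.

For $c\ne E_\alpha$, (C2) applied to $\alpha\cup\beta$ gives
$$2\,i(c,a_\alpha)=i(c,E_\alpha)\le4\,i(c,\alpha)+4\,i(c,\beta).$$
For $c=E_\alpha$ we have $i(c,a_\alpha)=4=2\,i(c,\beta)$. Sum over the components. ∎

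Taking $Z=W_\alpha$ in this proof shows that $i(E_\alpha,E_\alpha)=6$.

**Proposition 4.3.** *Let $T\subset M$ be a torus with $[T]\neq0$ in $H_2(M)$. If $M$ is good, then $\mu(M)\ge\mu(M|T)$. If $M$ is closed, then $h(M)\ge2\mu(M|T)$.*

*Proof.* If $M$ has boundary, choose sutures realizing $\mu(M)$. Let $Z$ be the exterior of an essential simple closed curve $c\subset T$. On the new boundary torus, let $\beta$ be the meridian and let $\alpha$ be the slope induced by $T$. Choose weights so that the $\beta$-filling gives the pullback to $M^\circ$ of the generic character $\theta$ of $M$. Then Lemma 4.2 applies to $Z$.

In $Z(\alpha)$, the annulus $T\cap Z$ caps off to a sphere of weight $\theta(T)\neq1$. So $i(\gamma_Z,\alpha)=0$, by (S2) and (B2).

Decomposing $(Z,\alpha)$ along the same annulus, with one end in each of $R_\pm$, gives $M|T$ with two sutures of slope $c$ on each copy of $T$. For these sutures,
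$$h(M|T)\le h(Z,\alpha)\le i(\gamma_Z,a_\alpha)\le2\,i(\gamma_Z,\beta)\le2\dim SFH(M^\circ;\theta).$$
The right side is $4h(M)$ if $M$ has boundary, and $2h(M)$ if $M$ is closed. Since $M|T$ has two more boundary tori than $M$, both claims follow. ∎

## 5. Null-homologous tori

The next proposition replaces $\gamma_Z$ by a collection containing many arcs.

**Proposition 5.1.** *Let $Z$ be a bordered piece with $\partial Z\ne T$, with weights in a field $\Bbbk$ and $\theta(T)=1$. Fix a slope $\alpha$. There is a finite collection $\mathfrak b$ of closed curves and $r$ essential arcs, with*
$$2r\ge h(Z,\alpha),$$
*such that every weighted bordered piece $X$ with connected boundary satisfies*
$$i(\mathfrak b,\gamma_X)\le\langle Z,X\rangle\le i(\mathfrak b,\gamma_X)+2\sum_cn_c(\mathfrak b)\,n_c(\gamma_X).\tag{2}$$

*Proof.* **Step 1: deforming the weights.** Intersection with an arc from $T$ to another boundary torus gives a homomorphism $\nu\colon H_2(Z)\to\mathbb Z$ with $\nu(T)=1$. Extend $\nu$ to all domains, and multiply the weights by $(1+s)^\nu\in\Bbbk[[s]]$. Let $\mathcal N_j$ be the resulting type D structure modulo $s^j$, regarded over $\Bbbk$. Let $\gamma_j$ be its multicurve with the peripheral components deleted.

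Do the same for $W_\alpha$, starting from trivial weights and using a variable $s'$. This gives $\mathcal N'_j$, with multicurve $\delta_j$.

No component of $\delta_j$ is peripheral. Indeed, $\mathcal N_j'$ is an iterated extension of $j$ copies of $\mathcal N(W_\alpha)$. By Lemma 4.1 it therefore pairs trivially with the peripheral curve carrying any local system. But a peripheral summand would pair non-trivially with its dual, because that pairing computes its endomorphisms.

The same filtration and (B3) show that, for $\Delta(\alpha,\beta)=1$,
$$i(\delta_j,a_\beta)\le4j.\tag{3}$$

**Step 2: two pairings.** We use repeatedly that the cone of an injective chain map is quasi-isomorphic to its cokernel.

Pair the deformed $Z$ with $X$. The sphere $S_0$ has weight $(1+s)^{\pm1}$. By (S2), the pairing is the cone of $s$ on a finite free complex $C$ over $\Bbbk[[s]]$. Modulo $s^j$, it is quasi-isomorphic to the cone of $s^j=0$ on $C/sC$. This does not depend on $j$, so
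$$\langle\mathcal N_j,\mathcal N(X)\rangle=\langle Z,X\rangle\qquad\text{for all }j\geq1.\tag{4}$$
The same holds for $\mathcal N_j'$ and $W_\alpha$.

Now pair the deformed $Z$ with the deformed $W_\alpha$. Choose the sign of the second deformation so that $S_0$ has weight $(1+s)/(1+s')$. By (S2), the pairing is the cone of $s+s'$ on a twisted complex $C'$ for $(Z,\alpha)$ over $\Bbbk[[s,s']]$.

Put $\bar C=C'/(s+s')C'$. Modulo $(s^j,s'^j)$, the pairing is quasi-isomorphic to two copies of $\bar C/s^j\bar C$. By (S1), the homology of $\bar C$ over $\Bbbk((s))$ has dimension at least $h(Z,\alpha)$. The Smith normal form of its differential then gives
$$\langle\mathcal N_j,\mathcal N_j'\rangle\ge2j\,h(Z,\alpha).\tag{5}$$

**Step 3: the limit.** Apply (4) to solid tori. It shows that $\gamma_j$ and $\delta_j$ meet $\alpha\cup\beta$ a bounded number of times. In particular, they have a bounded number of components, counted with multiplicity.

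The complement of $\alpha\cup\beta$ is a once-punctured square $Q$. Apart from copies of $\alpha$ and $\beta$, the geodesics $\gamma_j$ and $\delta_j$ are cut into boundedly many chords of $Q$. Up to homotopy, a chord is determined by the sides containing its ends and by its winding number about the puncture.

Pass to a subsequence along which the cyclic sequences of sides are constant, and each winding number is either constant or tends to $\pm\infty$. Call chords of the second kind *long*.

Replace each long chord of $\gamma_j$ by two rays to the puncture. The result is a collection $\mathfrak b$ of closed curves and $r$ arcs, independent of $j$ up to homotopy. The lifts of $Q$ to $\mathbb H^2$ are convex and correspond bijectively to the lifted cusps. A geodesic never returns to a lift that it has left, so the arcs of $\mathfrak b$ are essential.

Conversely, $\gamma_j$ is obtained from $\mathfrak b$ by joining its $2r$ ends in pairs by spirals, which can be drawn arbitrarily near the puncture. So $i(\gamma_j,c)\le i(\mathfrak b,c)$ for every closed curve $c$.

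For fixed $c$ and large $j$, each long geodesic chord enters a cusp neighborhood disjoint from $c$. Cutting the chords there gives the reverse inequality. Hence $i(\gamma_j,\gamma_X)=i(\mathfrak b,\gamma_X)$ for large $j$.

For large $j$, no component with a long chord occurs in $\gamma_X$. By Lemma 4.2, neither does the peripheral curve. Now (4) and (B2) give (2).

**Step 4: counting the arcs.** Let $L_j$ be the sum of the absolute winding numbers of the long chords of $\delta_j$. Each full turn crosses both ends of $a_\beta$. So (3) gives $2L_j\le4j+O(1)$.

Draw both multicurves as fixed pictures together with spirals, placing the spirals of $\gamma_j$ nearer the puncture than those of $\delta_j$. Each of the $2r$ ends of $\mathfrak b$ then crosses the spirals of $\delta_j$ at most $L_j+O(1)$ times. The number of other crossings is bounded, and so is the correction term in (B2). Therefore
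$$\langle\mathcal N_j,\mathcal N_j'\rangle\le2rL_j+O(1)\le4rj+O(1).$$
Compare this with (5) and let $j\to\infty$. ∎

**Proof of Theorem D.** By Proposition 4.3 we may assume $[T]=0$. Then $M=Z\cup_TX$ with $\partial X=T$. Choose sutures on the $k$ tori of $\partial M$ realizing $\mu(M)$. Choose weights giving the pullback to $M^\circ$ of the generic character of $M$. Then $\theta(T)=1$ and $\langle Z,X\rangle=2h(M)$.

By (C3), (B3) and (S1), every essential arc meets $\gamma_X$ at least $2\mu(X)$ times. Proposition 5.1 gives
$$2h(M)\ge i(\mathfrak b,\gamma_X)\ge2r\,\mu(X)\ge h(Z,\alpha)\,\mu(X).\tag{6}$$
Dividing by $2^{k+1}$ gives $\mu(M)\ge\mu(Z)\mu(X)$. ∎

Cutting along all JSJ tori, and using Lemma 3.3 and Corollary 3.4, we obtain the following.

**Corollary 5.2.** *If $M$ is good, with JSJ pieces $P_i$, then $\mu(M)\ge\prod\mu(P_i)\ge2^{n(M)}$.*

## 6. Pieces with one boundary torus

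These pieces can have $\mu=1$, as the trefoil exterior does. Counting them needs a further argument.

**Lemma 6.1.** *Let $X\ne\mathcal K$ be good with connected boundary, and take any weights in a field. Suppose that $\gamma=\gamma_X$ satisfies $i(\gamma,a_w)=2$ for some slope $w$. Then:*

1. *$\gamma$ fills the punctured torus;*
2. *every essential arc other than $a_w$ meets $\gamma$ at least three times;*
3. *there are slopes $\sigma_\pm$ with $\Delta(\sigma_\pm,w)=1$ and $\Delta(\sigma_+,\sigma_-)=2$, such that $i(b,\sigma_\pm)\le2\,i(b,\gamma)$ for every curve or arc $b$.*

*Proof.* By Lemma 3.3 and (C3), $\mu(X)=1$ and every essential arc meets $\gamma$ at least twice.

*The surface $S$ of Lemma 3.3 is not an annulus.* Suppose it is. A neighborhood of $S\cup\partial X$ is then a circle bundle over a once-punctured Möbius band, which has $\mu\ge2$ by Lemma 3.2. By Theorem D, its inner boundary torus must be compressible, so it bounds a solid torus. Thus $X$ is Seifert fibered over the Möbius band with at most one exceptional fiber.

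With no exceptional fiber, $X=\mathcal K$. With one, $X$ is the union of $\mathcal K$ and a cable space, so $\mu(X)\ge2$. Both cases are excluded. Hence Lemma 3.3 gives $i(\gamma,a_\lambda)\ge4$, and so $w\neq\lambda$.

*The word of $\gamma$.* By (B4), each component of $\gamma$ is homologous to a multiple of $\lambda$. So none is the curve $w$, and each meets $a_w$. A component meeting $a_w$ once is simple, and hence equals $\lambda$. If there were one, we would have $\gamma=2\lambda$, which misses $a_\lambda$. Thus $\gamma$ is a single curve of multiplicity one. By (C1) it has the form $yx^iy^{\pm1}x^j$, where $x$ has slope $w$.

Suppose the sign is negative. Then $\gamma$ misses $w$, so $\widehat{HF}(X(w);\theta)=0$. The core of the filling is rationally null-homologous. Its knot complex over $\Bbbk[[U,V]]$ has a reduced model with two generators $\xi,\eta$. This model becomes acyclic when either variable is set to zero and the other is inverted.

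In particular the differential is non-zero. By the $\mathbb Z/2$-grading, $\partial\xi=p\eta$ and $\partial\eta=q\xi$ with $pq=0$; say $q=0$. Then $p$ contains both a positive pure power of $U$ and a positive pure power of $V$. This contradicts homogeneity in the Alexander grading, in which $U$ and $V$ have opposite non-zero degrees.

So the sign is positive. After a change of basis, $\gamma=y^2x^m$ with $m\ge1$. The slopes at distance one from $w$ are the slopes $v_j$ of $yx^j$. By (C1),
$$i(\gamma,a_{v_j})=|j|+|m-j|\ge m.\tag{7}$$
If $m=1$, then $\gamma$ is simple and misses $a_\lambda$. If $m=2$, then $\lambda=v_1$ and $i(\gamma,a_\lambda)=2$. Hence $m\ge3$.

*Statements 1 and 3.* Cut along $a_w$. In the resulting annulus, $\gamma$ consists of two spanning geodesic segments whose twisting differs by $m$. They cross at least $m-1\ge2$ times.

The parts between two consecutive crossings form a loop homotopic to $x$. Following $\gamma$ from one of these crossings until it first returns there gives a loop $u$ that crosses $a_w$ once. Each of these two loops uses each edge at most once. They generate $\pi_1$, so $\gamma$ fills. By (C2), the slopes $\sigma_\pm$ of $ux^{\pm1}$ satisfy statement 3.

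*Statement 2.* Let $D$ be the complementary region of $\gamma$ containing the puncture. The other regions are convex polygons. No edge has $D$ on both sides, since an essential arc would then meet $\gamma$ only once.

A geodesic arc meeting $\gamma$ twice therefore consists of two rays in $D$ and one chord, possibly degenerate, of a polygon. Such an arc is embedded, and two such arcs cross at most once.

Suppose $a_v\ne a_w$ is such an arc. If it misses $a_w$, then $\Delta(v,w)=1$. If it crosses $a_w$ once, then half of $a_v$ and half of $a_w$ form an arc that meets $\gamma$ twice and has slope at distance one from $w$. Both cases contradict (7). ∎

**Proposition 6.2.** *Let $M$ be obtained from a good manifold $M_0$ by gluing on $\ell$ good manifolds, each with connected boundary and none equal to $\mathcal K$. If $M$ has at least two boundary tori, then $\mu(M)\ge(11/10)^\ell$.*

*Proof.* We induct on $\ell$. The case $\ell=0$ is Lemma 3.3.

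Write $M=Z\cup X$, where $X$ is one of the glued manifolds. By induction, $\mu(Z)\ge(11/10)^{\ell-1}$. Choose sutures, weights and $\mathfrak b$ as in the proof of Theorem D. If every essential arc meets $\gamma_X$ at least three times, the argument of (6) gives $\mu(M)\ge\frac32\mu(Z)$, and we are done.

Otherwise Lemma 6.1 applies, by (C3). Gordon and Luecke [GL] proved that two slopes giving reducible fillings of an irreducible manifold have distance at most one. So $M_0(\sigma)$ is irreducible for some $\sigma\in\{\sigma_+,\sigma_-\}$. It has at least two boundary tori, so it is good. By induction, $\mu(Z(\sigma))\ge(11/10)^{\ell-1}$.

Let $a$ be the number of copies of $a_w$ in $\mathfrak b$. Let $I$ be the intersection number of the rest of $\mathfrak b$ with $\gamma_X$. Proposition 5.1 and Lemma 6.1 give
$$2a+I\le2h(M),\qquad h(Z,\alpha)\le2r\le2a+\tfrac23I,\qquad2h(Z(\sigma))\le a+2I.$$
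The last inequality is (2) for the filling solid torus. A copy of $\sigma$ in $\mathfrak b$ contributes $2$ to the correction term there. Since $\gamma_X$ fills, it also contributes at least $2$ to $2I$.

Combining the three inequalities,
$$\tfrac9{10}\,h(Z,\alpha)+\tfrac15\cdot2h(Z(\sigma))\le2a+I\le2h(M).$$
After normalizing, $\mu(M)\ge\frac9{10}\mu(Z)+\frac15\mu(Z(\sigma))\ge(11/10)^\ell$. ∎

## 7. Proofs of Theorems A, B and C

**Proof of Theorem A.** The torus $F$ is non-separating, hence incompressible, and $Y|F$ is good. The exact triangle relating $\widehat{HF}$ and $HF^+$, together with (S1) and Proposition 4.3, gives
$$2d(Y,\omega)\ge\dim\underline{\widehat{HF}}(Y;\Lambda_\omega)\ge h(Y)\ge2\mu(Y|F).$$
Corollary 5.2 gives $d\ge2^n$. Proposition 6.2 gives $d\ge(11/10)^\ell\ge2^{\ell/8}$. Hence $d^9\ge2^{n+\ell}$.

For sharpness, recall from [AN, §5] that the zero-surgery on a genus one knot $K\subset S^3$ has $d=\dim\widehat{HFK}(K,1)$. This equals $2$ for $5_2$ and for the $2$-twisted Whitehead doubles of the right-handed trefoil. By [BS], $Y|F$ is a cable space in the first case. In the second, it is the union of a trefoil exterior and $(\text{pair of pants})\times S^1$.

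Glue $n$ copies of either manifold in a cycle, without matching Seifert fibers. By excision [Ba], the result has $d=2^n$. In both cases $n(Y|F)=n$, and in the second $N(Y|F)=2n$. Torus bundles give the case $n=0$. ∎

Theorem B needs one more lemma.

**Lemma 7.1.** *If $Y=Z\cup X$, where $Z$ and $X$ are good with connected boundary, then $h(Y)\ge2\mu(Z)$.*

*Proof.* Choose weights giving the generic character of $Y$, and make $\gamma_X$ geodesic. Every essential arc meets $\gamma_X$ at least twice. So the complementary region $D$ containing the puncture is a punctured disk, and any edge with $D$ on both sides has multiplicity at least two. Thus the boundary loop of $D$ uses no edge more often than its multiplicity.

We claim there is a path $g$ in $\gamma_X$ that forms an essential arc together with two rays in $D$, and that uses no edge twice and no edge of $\partial D$. If the closures of two lifts of $D$ meet, take $g$ constant. Otherwise, follow a geodesic containing an edge of $\partial D$, from the point where it leaves $\bar D$ until it first returns. By convexity, a lift of this path ends on a different lift of $D$. This proves the claim.

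By (C3) we may assume that the arc is embedded, say equal to $a_v$. Then $E_v$ can be drawn using $g$ twice and the boundary loop of $D$ twice. For a component $c\ne E_v$ of $\gamma_Z$, Lemma 4.2 and (C2) give
$$2\,i(c,a_v)=i(c,E_v)\le2\,i(c,\gamma_X).$$

For $c=E_v$ we also have $i(c,a_v)=4\le i(c,\gamma_X)$. Indeed, either $\gamma_X$ contains $E_v$, which contributes $6$, or $i(E_v,\gamma_X)=2\,i(a_v,\gamma_X)\ge4$.

Summing over the components gives $h(Y)\ge i(\gamma_Z,\gamma_X)\ge i(\gamma_Z,a_v)\ge2\mu(Z)$. ∎

**Proof of Theorem B.** By (S1) it suffices to bound $h(Y)$. If some JSJ torus $F$ is non-separating, then $h(Y)\ge2\mu(Y|F)$, and we conclude as in Theorem A.

Otherwise the JSJ graph is a tree. Let $X$ be any leaf and let $Z$ be its complement. Lemma 7.1 and Corollary 5.2 give $h(Y)\ge2\mu(Z)\ge2^{n+1}$.

We claim that also $h(Y)\ge(11/10)^\ell$. This is clear if $\ell\le2$. Otherwise, let $M$ be the complement of two leaves different from $\mathcal K$. Lemma 7.1, Theorem D and Proposition 6.2 give
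$$h(Y)\ge2\mu(M)\ge2\,(11/10)^{\ell-2}\ge(11/10)^\ell.$$
As before, $h(Y)^9\ge2^N$.

Now let $Y$ be a rational homology sphere with $\kappa$ pieces equal to $\mathcal K$, so that $N+\kappa=\tau+1$. The Klein bottles in these pieces are independent in $H_2(Y;\mathbb F_2)$, since each meets some loop once that misses the others. So $\dim\widehat{HF}(Y)\ge|H_1(Y)|\ge2^\kappa$. Therefore $(\dim\widehat{HF}(Y))^{10}\ge2^{\tau+1}$.

For the upper bound, splice a trefoil to the $(\tau-1)$-fold iterated Whitehead double of a trefoil. This homology sphere has $\tau$ JSJ tori. Its Floer complex is a tensor product of two fixed modules and $\tau-1$ copies of a fixed bimodule, so it has at most $C^\tau$ generators. ∎

**Proof of Theorem C.** Let $X$ be the exterior of $K$, with meridian $\mathfrak m$. Put $q=\dim\widehat{HFK}(K)=i(\gamma_X,a_{\mathfrak m})$. We first show that $2\mu(X)\ge q-1$.

Cut the punctured torus along $a_{\mathfrak m}$. The result is an annulus with one copy of the puncture on each boundary circle, and it contains $q$ segments of $\gamma_X$. At most one segment spans the annulus, because $i(\gamma_X,\mathfrak m)\le\dim\widehat{HF}(S^3)=1$. Each other segment separates the puncture on its own boundary circle from the opposite circle.

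For $v\ne\mathfrak m$, the arc $a_v$ contains a path from each of the two punctures to the opposite circle. Hence $i(\gamma_X,a_v)\ge q-1$. Since $H_2(X)=0$, this proves $2\mu(X)\geq q-1$.

The exterior $M_P$ of $P$ in the solid torus is good, has two boundary tori, and is not $T^2\times I$. So $\mu(M_P)\ge2$ by Corollary 5.2. Theorem D now gives
$$\dim\widehat{HFK}(P(K))\ge2\mu(M_P\cup X)\ge\mu(M_P)\,(q-1)\ge2q-2.$$
The left side is odd, so it is at least $2q-1$.

For sharpness take $K=T_{2,2g+1}$, which has $q=2g+1$. Its $(2,4g-1)$-cable is an L-space knot [He], with Alexander polynomial
$$(1+t^{4g+2})\sum_{i=0}^{g-1}t^{4i}\;-\;t\sum_{i=0}^{2g-1}t^{4i}\;+\;t^{4g-1}.$$
This has $4g+1$ terms, so the cable has $\dim\widehat{HFK}=2q-1$. ∎
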